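\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.15in]{geometry}
\numberwithin{equation}{section}
\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\newcommand{\R}{\mathbb R}
\newcommand{\Dir}{\mathcal D}
\newcommand{\cH}{\mathcal H}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cV}{\mathcal V}
\newcommand{\cX}{\mathcal X}
\newcommand{\ev}{\mathrm{ev}}
\newcommand{\be}{\mathbf e}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\Span}{span}
\DeclareMathOperator{\Id}{Id}

\title{Minimal immersions of Morse index one in every dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
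For every $n\ge3$ we prove that a complete connected minimal immersion $M^n\to\R^{n+1}$ with finite total curvature and Morse index one is a catenoid. We assume neither embeddedness nor two-sidedness. This was known for embeddings, and for two-sided immersions in $\R^4$ and $\R^8$. The new ingredient is a lower bound for the index that comes from harmonic spinors. We also improve the coefficient in the known index--topology estimates from order $n^{-2}$ to order $n^{-1}$, and we show that the classification fails in $\R^8$ without finite total curvature.
\end{abstract}

\maketitle

\section{Introduction}

Throughout, $N=n+1\ge4$ and $x:M^n\to\R^N$ is a complete connected minimal immersion with shape operator $A$. Its Morse index $\Ind(M)$ is the index of
\[
Q(u,u)=\int_M|\nabla u|^2-|A|^2u^2
\]
on compactly supported sections of the normal bundle. If $M$ has \emph{finite total curvature}, meaning $\int_M|A|^n<\infty$, then it has finitely many ends, each asymptotic to a hyperplane. Let $k$ be the number of ends, let $\nu_1,\dots,\nu_k$ be unit normals to these hyperplanes, and put
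\[
d=\dim\Span\{\nu_1,\dots,\nu_k\},\qquad b_1=\dim H^1(M;\R).
\]
If $M$ is embedded, then $d=1$.

\subsection*{Previous results}
In $\R^3$ the two-sided surfaces of index one are the catenoid and Enneper's surface \cite{CT,LR}. The higher-dimensional catenoid has index one \cite{TZ}. For $N\ge4$ and $M$ non-flat with finite total curvature, the best previous results known to us are the following.
\begin{itemize}
\item Chodosh and Gianocca \cite[Theorem 1.1]{CG} proved that an \emph{embedded} $M$ of index one is a catenoid.
\item The same holds for two-sided immersions when $N=4$ \cite[Theorem 10.1]{CG}, and when $N=8$ by work of J.~Li \cite{JLi}. These proofs use self-duality and $\mathrm{Spin}(7)$. As observed at the end of \cite{JLi}, the structure they need forces $S^{N-1}$ to be parallelizable, so it exists for no other $N\ge4$.
\item For embedded $M$, J.~Li \cite{JLi}, improving on C.~Li \cite{CLi}, proved
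\begin{equation}\label{eq:old}
\Ind(M)\ge1+\frac{2(b_1+k-2)}{n(n+1)}.
\end{equation}
The stronger bound $\Ind(M)\ge1+(b_1+k-2)/n$ is known for embedded $M$ when $N=4$ \cite[Theorem 10.2]{CG} and when $N=8$ \cite{JLi}.
\end{itemize}

\subsection*{New results}
In Theorems \ref{A}--\ref{C}, $M$ may have self-intersections and may be one-sided.

\begin{mainthm}\label{A}
Let $n\ge3$. A complete connected minimal immersion $M^n\to\R^{n+1}$ with finite total curvature and $\Ind(M)=1$ is a higher-dimensional catenoid.
\end{mainthm}

For two-sided immersions with $N\le6$, finite index implies finite total curvature \cite{Tys,CL,CLMS,Maz}; see \cite[Theorem A.2]{CG}. Hence every complete connected two-sided minimal hypersurface of index one immersed in $\R^5$ or $\R^6$ is a catenoid.

The main step is a new kind of index bound.

\begin{mainthm}\label{B}
If $M$ is non-flat and has finite total curvature, then $\Ind(M)\ge\min\{d,n\}$.
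\end{mainthm}

A \emph{Hadamard matrix} of order $m$ is an $m\times m$ matrix with entries $\pm1$ and orthogonal columns. One exists when $m$ is a power of $2$, and when $m-1$ is a prime power congruent to $3$ modulo $4$ \cite{Pal}. So the least such order $m\ge N$ satisfies $m\le2n$, and $m/n\to1$ as $n\to\infty$.

\begin{mainthm}\label{C}
Let $M$ be non-flat with finite total curvature, and let $m\ge N$ be the order of a Hadamard matrix.
\begin{enumerate}
\item We have $\Ind(M)\ge\dfrac{b_1+k-1}{m-1}$. If $d=1$, then $\Ind(M)\ge\dfrac{b_1+k+n-2}{m-1}$.
\item If $m=N$, as is possible for instance for $N=4,8,12,16,20,24,28,32$, then
\[
\Ind(M)\ge\min\{d,n\}+\frac{b_1+k-2}{n}.
\]
\end{enumerate}
\end{mainthm}

Part (1) and Theorem \ref{A} together imply \eqref{eq:old} in every dimension, and they replace its quadratic denominator by a linear one. Part (2) is an equality for the catenoid. It extends the bounds known for embeddings in $\R^4$ and $\R^8$ to immersions in infinitely many dimensions.

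Finally, the curvature hypothesis in Theorem \ref{A} cannot be dropped in general.

\begin{mainthm}\label{D}
There is a properly embedded minimal hypersurface in $\R^8$, diffeomorphic to $\R^2\times S^5$, with Morse index one.
\end{mainthm}

\subsection*{Method}
Let $\widehat I$ be the index of $Q$ on test functions that may tend to an arbitrary constant on each end. Theorem \ref{B} follows from the two inequalities
\[
k-1\ \le\ \widehat I\ \le\ \Ind(M)+k-1-\min\{d,n\}.
\]
The first uses harmonic spinors that are constant at infinity, as in Witten's proof of the positive mass theorem \cite{Wit}. (For $L^2$ harmonic spinors on stable minimal hypersurfaces, see \cite{BP}.) The second uses the translation Jacobi fields and the dilation Jacobi field $Z$. Chodosh and Gianocca discovered that $Q(Z,Z)>0$ when $d=1$. We show that this holds whenever $d\le n$.

For Theorems \ref{A} and \ref{C} we also use harmonic $1$-forms, following \cite{Ros,Sav,CLi} and especially \cite{CG}. The new point there is to let the ``admissible pairings'' of \cite{CG} be operator-valued. This avoids the parallelizability obstruction.

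\section{Preliminaries}

Until Section \ref{sec:example}, $M$ is non-flat and has finite total curvature.

\subsection{Quoted results}
We write $O_*(r^{-s})$ for a function whose derivatives of each order $j\ge0$ are $O(r^{-s-j})$, and define $o_*$ in the same way. Besides standard elliptic theory we use four facts.

\smallskip
\noindent\textbf{(F1)} (\cite{And,Sch}; see \cite[Theorem A.4]{CG}.) Outside a compact set, $M$ is a disjoint union of ends $\Sigma_1,\dots,\Sigma_k$. Each is a graph $x=y+v_\alpha(y)\nu_\alpha$ over $\{r=|y|>R_0\}\subset\Pi_\alpha=\nu_\alpha^\perp$, with
\[
v_\alpha=h_\alpha+a_\alpha r^{2-n}+O_*(r^{1-n}).
\]
(For one-sided $M$ one may apply this to the two-sided double cover. The deck involution permutes its ends freely, since $x$ is injective on each end.)

\smallskip
\noindent\textbf{(F2)} (\cite{Sch}.) If $k=2$, then $M$ is a catenoid. (Sidedness is no issue here: when $k=2$, the monotonicity formula shows that $M$ is embedded, hence two-sided.)

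\smallskip
\noindent\textbf{(F3)} (\cite[Lemma B.1]{CG}, based on \cite{Bar}.) Let $g=\delta+O_*(r^{-2})$ be a metric outside a ball in $\R^n$. Let $f\not\equiv0$ be $g$-harmonic with $f\to0$ at infinity. Then $f=f^\circ+o_*(r^{2-n-j})$ for some integer $j\ge0$, where $f^\circ\not\equiv0$ is Euclidean harmonic on $\R^n\setminus\{0\}$ and homogeneous of degree $2-n-j$. We call $f^\circ$ the \emph{leading term} of $f$. Taking components, the same holds for vector-valued $f$.

\smallskip
\noindent\textbf{(F4)} (\cite[Propositions 6.7 and 6.8]{CG}.) Let $N\ge4$. Every $N$-dimensional subspace of $\Lambda^2\R^N$ contains some $\eta\ne0$ with the following property. There are a positive semidefinite symmetric operator $P$ on $\Lambda^2\R^N$ and a linear map $\Xi:\Lambda^4\R^N\to\R$ such that
\[
P\eta=0,\qquad \ip{P\xi}{\zeta}=\ip{\xi}{\zeta}+\Xi(\xi\wedge\zeta)\quad\text{for all }\xi,\zeta.
\]

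\subsection{Conventions}
Let $\nu$ be a local unit normal, so that $\partial_X\nu=-AX$, and let $L=\Delta+|A|^2$. A quantity is \emph{odd} if it changes sign with $\nu$, and \emph{even} if it does not depend on the choice of $\nu$. Thus $\nu$ and $A$ are odd, and sections of the normal bundle are odd functions. Everything we integrate is even. For two-sided $M$ the distinction can be ignored.

On $\Sigma_\alpha$ we use the normal $\nu=(\nu_\alpha-Dv_\alpha)/\sqrt{1+|Dv_\alpha|^2}$, where $D$ is the Euclidean derivative on $\Pi_\alpha$. Then
\[
\nu=\nu_\alpha+O_*(r^{1-n}),\qquad A=O_*(r^{-n}),\qquad g=\delta+O_*(r^{2-2n}).
\]
Since $M$ is analytic and non-flat, no $v_\alpha$ is constant. Let $M_R$ be $M$ with $\{r>R\}$ removed from every end. Let $\zeta_R$ be a cutoff equal to $1$ on $M_R$ and supported in $M_{2R}$, with $|\nabla\zeta_R|\le C/R$.

Pointwise computations use an orthonormal tangent frame $e_1,\dots,e_n$ with $\nabla e_j=0$ at the given point. At that point $\partial_ie_j=\ip{Ae_i}{e_j}\nu$. The standard basis of $\R^N$ is $\be_1,\dots,\be_N$.

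\subsection{Function spaces}
Put $\rho=(1+|x|^2)^{1/2}$. Let $H$ be the Hilbert space of odd functions $u\in W^{1,2}_{\rm loc}$ with $\int|\nabla u|^2+\rho^{-2}u^2<\infty$. The cutoffs $\zeta_R$ show that smooth compactly supported functions are dense in $H$.

Minimality gives $\Div(\rho^{-2}x^\top)\ge(n-2)\rho^{-2}$. Multiplying by $u^2$ and integrating by parts yields Hardy's inequality
\begin{equation}\label{eq:hardy}
\|u/\rho\|_{L^2}\le\tfrac2{n-2}\|\nabla u\|_{L^2}\qquad(u\in H).
\end{equation}
Since $\rho|A|\to0$ at infinity, Rellich's theorem shows that $u\mapsto|A|u$ is compact from $H$ to $L^2$. Hence $Q$ has finite index on $H$. By density this index is $I:=\Ind(M)$.

Let $\chi_\alpha$ be a smooth function supported in $\Sigma_\alpha$ and equal to $1$ near infinity there. Put
\[
\widehat H=H\oplus\Span\{\chi_1,\dots,\chi_k\}.
\]
This space contains every smooth odd function that equals a constant plus $O_*(r^{2-n})$ on each end. Such a function lies in $H$ exactly when all the constants vanish. The form $Q$ is continuous on $\widehat H$, and we write $\widehat I\le I+k$ for its index there. The spaces $H^\ev$ and $\widehat H^\ev$ of even functions are defined in the same way, and \eqref{eq:hardy} and the compactness statement hold on $H^\ev$ too.

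Let $E$ be a finite-dimensional Euclidean space. For $\Phi\in\widehat H\otimes E$, we define $Q(\Phi,\Phi)$ by summing over orthonormal components. For $\varphi\in\widehat H$, we define $Q(\varphi,\Phi)\in E$ componentwise.

\begin{lemma}\label{lem:linear}
Let $X$ be a subspace with $H\subset X\subset\widehat H$, on which $Q$ has index $i$. Let $\varphi_1,\dots,\varphi_i$ be a basis of a negative definite subspace of $X$. If $\Phi\in X\otimes E$ and $Q(\varphi_l,\Phi)=0$ for all $l$, then $Q(\Phi,\Phi)\ge0$, and equality implies $L\Phi=0$. In particular, $Q$ has index at most $i\dim E$ on $X\otimes E$.
\end{lemma}

\begin{proof}
It suffices to treat $E=\R$. Let $X_+$ be the $Q$-orthogonal complement of the $\varphi_l$ in $X$. By maximality of $i$, we have $Q\ge0$ on $X_+$. If $u\in X_+$ and $Q(u,u)=0$, then Cauchy--Schwarz gives $Q(u,X_+)=0$. Hence $Q(u,X)=0$, and so $Lu=0$.
\end{proof}

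\section{The upper bound for $\widehat I$}

The functions $t_p=\ip{\nu}{p}$, for $p\in\R^N$, and $Z=\ip{x}{\nu}$ satisfy $Lt_p=LZ=0$. On $\Sigma_\alpha$,
\begin{equation}\label{eq:jacobi}
\begin{aligned}
t_p&=\ip{\nu_\alpha}{p}+O_*(r^{1-n}),\\
Z&=\frac{v_\alpha-\ip{y}{Dv_\alpha}}{\sqrt{1+|Dv_\alpha|^2}}=h_\alpha+(n-1)a_\alpha r^{2-n}+O_*(r^{1-n}).
\end{aligned}
\end{equation}
So these functions lie in $\widehat H$, and by density they are $Q$-orthogonal to $H$. Since $\nabla t_p=O(r^{-n})$, integration by parts also gives $Q(t_p,\chi_\alpha)=0$. Thus $Q(t_p,\widehat H)=0$.

\begin{lemma}\label{lem:Z}
If $w$ is a unit vector orthogonal to $\nu_1,\dots,\nu_k$, then
\[
Q(Z,Z)=n(n-1)\int_M\ip{\nu}{w}^2>0.
\]
\end{lemma}

\begin{proof}
On $\Sigma_\alpha\cap\partial M_R$, write $\hat y=y/R$. The outer conormal is
\[
\vartheta=\hat y+(\partial_rv_\alpha)\nu_\alpha+O(R^{2-2n}),
\]
and the area element is $1+O(R^{2-2n})$ times that of the round sphere of radius $R$. By \eqref{eq:jacobi},
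\begin{equation}\label{eq:flux1}
Q(Z,Z)=\lim_{R\to\infty}\int_{\partial M_R}Z\,\partial_\vartheta Z=(n-1)(2-n)|S^{n-1}|\sum_\alpha h_\alpha a_\alpha .
\end{equation}

Now let $Y=x^\top-n\ip{x}{w}w^\top$. By minimality, $\Div Y=n-n|w^\top|^2=n\ip{\nu}{w}^2$. Since $w\in\Pi_\alpha$, on $\Sigma_\alpha\cap\partial M_R$ we have
\[
\ip{Y}{\vartheta}=R\bigl(1-n\ip{\hat y}{w}^2\bigr)+v_\alpha\,\partial_rv_\alpha+O(R^{3-2n}).
\]
The first term has mean zero on the round sphere. The errors, including the one from the area element, contribute $O(R^{2-n})$ to the flux of $Y$. Therefore
\begin{equation}\label{eq:flux2}
n\int_M\ip{\nu}{w}^2=(2-n)|S^{n-1}|\sum_\alpha h_\alpha a_\alpha .
\end{equation}
Comparing \eqref{eq:flux1} and \eqref{eq:flux2} gives the identity.

If $\ip{\nu}{w}\equiv0$, then $\partial_wv_\alpha\equiv0$. Since $v_\alpha\to h_\alpha$ at infinity, $v_\alpha$ is then constant, a contradiction.
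\end{proof}

Let $V=\Span\{\nu_1,\dots,\nu_k\}$. Let $\cJ$ be the span of the functions $t_p$ with $p\in V$, together with $Z$ if $d\le n$.

\begin{proposition}\label{prop:upper}
We have $\dim\cJ=\min\{d,n\}+1$ and $\cJ\cap H=0$. The index of $Q$ on $H\oplus\cJ$ is $I$. Consequently
\[
k\ge\min\{d,n\}+1\qquad\text{and}\qquad\widehat I\le I+k-1-\min\{d,n\}.
\]
\end{proposition}

\begin{proof}
Let $u=t_p+\lambda Z$ with $p\in V$, where $\lambda=0$ if $d=N$. Then $Q(u,u)=\lambda^2Q(Z,Z)\ge0$ by Lemma \ref{lem:Z}. Suppose $u\in H$. Then $Q(u,u)=0$, so $\lambda=0$. Next, $\ip{\nu_\alpha}{p}=0$ for every $\alpha$, so $p=0$. This proves the first sentence.

The sum $H\oplus\cJ$ is $Q$-orthogonal and $Q\ge0$ on $\cJ$, so the index on this sum is $I$. Its codimension in $\widehat H$ is $k-\dim\cJ$, which gives both inequalities.
\end{proof}

\section{Harmonic spinors and the proof of Theorem \ref{B}}\label{sec:spin}

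Fix a nonzero finite-dimensional Euclidean space $S$ on which vectors of $\R^N$ act linearly by symmetric operators, with
\[
vw+wv=2\ip{v}{w}.
\]
For example, take $S=\Lambda^*\R^N$ and let $v$ act by $v\wedge\cdot+\iota_v$. Note that $|v\psi|=|v||\psi|$ for $\psi\in S$. For a function $F:M\to S$, put $F_i=\partial_iF$ and
\[
\Dir F=\sum_ie_iF_i .
\]
This is an elliptic operator on the trivial bundle $M\times S$, and its definition needs no orientation. By minimality, $\sum_i\partial_ie_i=0$, so
\[
\Div\sum_i\ip{e_iF}{G}e_i=\ip{\Dir F}{G}+\ip{F}{\Dir G}.
\]
Thus $\Dir$ is formally skew-adjoint. The decay of $\nu-\nu_\alpha$ and of $A$ shows that $F\mapsto\nu F$ is a bounded injective map $\widehat H^\ev\otimes S\to\widehat H\otimes S$.

\begin{lemma}\label{lem:identity}
For every $F\in\widehat H^\ev\otimes S$,
\begin{equation}\label{eq:identity}
Q(\nu F,\nu F)=2\int_M|\Dir F|^2-\int_M|\nabla F|^2 .
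\end{equation}
\end{lemma}

\begin{proof}
Both sides are continuous in $F$. So we may assume that $F$ is smooth, and locally constant outside a compact set. Put $\tau=\sum_j\ip{F}{(Ae_j)\nu F_j}$. From $\partial_j(\nu F)=\nu F_j-(Ae_j)F$ we get
\begin{equation}\label{eq:pt1}
|\nabla(\nu F)|^2-|A|^2|\nu F|^2=|\nabla F|^2-2\tau .
\end{equation}
Since $\partial_ie_j=\ip{Ae_i}{e_j}\nu$ and the Hessian of $F$ is symmetric,
\[
\Dir^2F=\Delta F+\sum_j(Ae_j)\nu F_j .
\]
The vector field $Y=\sum_i\ip{F}{e_i\Dir F-F_i}\,e_i$ has compact support, and
\begin{equation}\label{eq:pt2}
\Div Y=|\Dir F|^2-|\nabla F|^2+\ip{F}{\Dir^2F-\Delta F}=|\Dir F|^2-|\nabla F|^2+\tau .
\end{equation}
Add twice \eqref{eq:pt2} to \eqref{eq:pt1} and integrate.
\end{proof}

\begin{lemma}\label{lem:kernel}
The kernel of $\Dir:\widehat H^\ev\otimes S\to L^2(M;S)$ has dimension at least $k\dim S$.
\end{lemma}

\begin{proof}
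Let $\Dir_0$ be the restriction of $\Dir$ to $H^\ev\otimes S$. By \eqref{eq:identity},
\begin{equation}\label{eq:garding}
\int_M|\nabla F|^2\le2\int_M|\Dir F|^2+\int_M|A|^2|F|^2 .
\end{equation}
By \eqref{eq:hardy} and the compactness of $F\mapsto|A|F$, it follows that $\Dir_0$ has finite-dimensional kernel and closed range.

Let $G\in L^2$ be orthogonal to the range. Then $\Dir G=0$ weakly, so $G$ is smooth. Applying \eqref{eq:garding} to $\zeta_RG$ gives
\[
\int_M|\nabla(\zeta_RG)|^2\le\int_M\bigl(2|\nabla\zeta_R|^2+|A|^2\bigr)|G|^2\le C\int_M|G|^2,
\]
with $C$ independent of $R$. Hence $G\in H^\ev\otimes S$, and so $G\in\ker\Dir_0$.

Thus $\Dir_0$ is Fredholm with nonnegative Fredholm index. Enlarging its domain by $k\dim S$ dimensions raises the Fredholm index by $k\dim S$. The lemma follows.
\end{proof}

\begin{proposition}\label{prop:lower}
$\widehat I\ge k-1$.
\end{proposition}

\begin{proof}
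Let $K$ be a complement of the constant functions in the kernel from Lemma \ref{lem:kernel}. Then $\dim K\ge(k-1)\dim S$. Since $M$ is connected, \eqref{eq:identity} gives
\[
Q(\nu F,\nu F)=-\int_M|\nabla F|^2<0\qquad\text{for }F\in K\setminus\{0\}.
\]
By Lemma \ref{lem:linear}, $\dim K\le\widehat I\dim S$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{B}]
Propositions \ref{prop:upper} and \ref{prop:lower} give $k-1\le I+k-1-\min\{d,n\}$.
\end{proof}

\section{Harmonic $1$-forms and operator-valued pairings}

This section adapts \cite[Sections 5, 7 and 8]{CG}. We give the proofs because we need them for immersions and for vector-valued forms. We identify $1$-forms with tangent vector fields, and write $\Lambda^j=\Lambda^j\R^N$.

\subsection{The forms}
Let $\cH$ be the space of closed and coclosed (even) $1$-forms $\omega$ such that, on each $\Sigma_\alpha$,
\[
\omega=d\bigl(\ip{q_\alpha}{x}+f_\alpha\bigr),\qquad q_\alpha\in\Pi_\alpha,\quad f_\alpha=O_*(r^{2-n}).
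\]
It contains the space $\cX=\{d\ip{p}{x}:p\in\R^N\}$, which has dimension $N$.

\begin{lemma}\label{lem:forms}
The map $\cH\to\bigoplus_\alpha\Pi_\alpha$, $\omega\mapsto(q_\alpha)$, is onto. Its kernel $\cH_0$ has dimension at least $b_1+k-1$.
\end{lemma}

\begin{proof}
Given $(q_\alpha)$, let $\eta$ be any smooth closed $1$-form equal to $d\ip{q_\alpha}{x}$ near infinity on each $\Sigma_\alpha$. One example is $d\sum_\alpha\chi_\alpha\ip{q_\alpha}{x}$. Then $\Div\eta$ has compact support. By \eqref{eq:hardy} there is a unique $f\in H^\ev$ with $\Delta f=-\Div\eta$.

Interior estimates on balls of radius $r/2$ give $f=O(r^{1-n/2})$, so $f\to0$. The function $|x|^{2-n}$ is superharmonic on $M\setminus\{x=0\}$. The maximum principle and interior estimates now give $f=O_*(r^{2-n})$. Thus $\omega=\eta+df\in\cH$, which proves surjectivity.

If $\eta$ has compact support, then $\omega\in\cH_0$. If moreover $\omega=0$, then $f$ is locally constant near infinity, hence zero there, and so $[\eta]=0$ in $H^1_c(M)$. Therefore $\dim\cH_0\ge\dim H^1_c(M)$. The ends are simply connected, so there is an exact sequence
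\[
0\to\R\to\R^k\to H^1_c(M)\to H^1(M)\to0 .
\]
This gives $\dim H^1_c(M)=b_1+k-1$.
\end{proof}

For $\omega\in\cH$ we have $\nu\wedge\omega=\nu_\alpha\wedge q_\alpha+O_*(r^{1-n})$ on $\Sigma_\alpha$. Hence $\nu\wedge\omega\in\widehat H\otimes\Lambda^2$. Define the tangential $2$-vector
\[
B_\omega=\sum_jAe_j\wedge\nabla_j\omega=O(r^{-2n}).
\]

\begin{lemma}\label{lem:B}
For $\omega,\eta\in\cH$,
\[
L(\nu\wedge\omega)=-2B_\omega\qquad\text{and}\qquad\int_M\nu\wedge\eta\wedge B_\omega=0\in\Lambda^4 .
\]
\end{lemma}

\begin{proof}
We have $\partial_j(\nu\wedge\omega)=-Ae_j\wedge\omega+\nu\wedge\nabla_j\omega$. Differentiating again and using $\Div A=0$ gives
\[
\Delta(\nu\wedge\omega)=-|A|^2\,\nu\wedge\omega-2B_\omega+\nu\wedge\Bigl(A^2\omega+\sum_j\nabla_j\nabla_j\omega\Bigr).
\]
The last bracket vanishes by Bochner's formula, since $\mathrm{Ric}=-A^2$.

For the second identity, consider the $\Lambda^4$-valued vector field with components
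\[
Y_j=\nu\wedge\eta\wedge A\omega\wedge e_j=O(r^{-n}).
\]
We compute $\sum_j\partial_jY_j$. The normal parts of the derivatives of tangent vectors are killed by the factor $\nu$. Also, $\sum_jTe_j\wedge e_j=0$ for every symmetric $T$. Apply this with $T=A$, with $T=\nabla\eta$, and with $T=\nabla_\omega A$, noting that $(\nabla_jA)\omega=(\nabla_\omega A)e_j$ by Codazzi. What remains is
\[
\Div Y=\nu\wedge\eta\wedge\sum_jA(\nabla_j\omega)\wedge e_j=\nu\wedge\eta\wedge B_\omega,
\]
where the last step uses the symmetry of $\nabla\omega$. The flux of $Y$ through $\partial M_R$ is $O(R^{-1})$.
\end{proof}

\subsection{Pairings}

\begin{definition}
A \emph{pairing} consists of nonzero finite-dimensional Euclidean spaces $U,E$ and a linear map $c:\Lambda^2\to\operatorname{Hom}(U,E)$ such that
\begin{equation}\label{eq:pairing}
c(\xi)^*c(\zeta)=\ip{\xi}{\zeta}\Id_U+\Xi(\xi\wedge\zeta)\qquad\text{for all }\xi,\zeta\in\Lambda^2,
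\end{equation}
for some linear map $\Xi:\Lambda^4\to\operatorname{End}(U)$.
\end{definition}

The admissible pairings of \cite{CG} are the case $U=\R$. The quality of the resulting index bound depends only on the ratio $\dim E/\dim U$.

\begin{lemma}\label{lem:hadamard}
If $m\ge N$ is the order of a Hadamard matrix, there is a pairing with $\dim E=(m-1)\dim U$.
\end{lemma}

\begin{proof}
Let $(\epsilon_{ta})$ be the matrix. For distinct $a,b\le N$, define the unit vector
\[
w_{ab}=m^{-1/2}(\epsilon_{ta}\epsilon_{tb})_{t=1}^m\in\R^m .
\]
Orthogonality of the columns shows that $w_{ab}$ is orthogonal to $\mathbf 1=(1,\dots,1)$. It also shows that $w_{ab}\perp w_{pq}$ whenever $\{a,b\}$ and $\{p,q\}$ share exactly one element.

Let $S$ be as in Section \ref{sec:spin}. Put $U=S$ and $E=\mathbf 1^\perp\otimes S$, and define
\[
c(\be_a\wedge\be_b)\psi=w_{ab}\otimes\be_a\be_b\psi\qquad(a\ne b).
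\]
This is antisymmetric in $a,b$, and
\[
c(\be_a\wedge\be_b)^*c(\be_p\wedge\be_q)=-\ip{w_{ab}}{w_{pq}}\,\be_a\be_b\be_p\be_q .
\]
The right side is the identity if $(a,b)=(p,q)$. It is zero if the two pairs share exactly one index. If all four indices are distinct, then $\ip{w_{ab}}{w_{pq}}=\frac1m\sum_t\epsilon_{ta}\epsilon_{tb}\epsilon_{tp}\epsilon_{tq}$ is symmetric in them. In that case the right side is totally antisymmetric, and we take it as the definition of $\Xi(\be_a\wedge\be_b\wedge\be_p\wedge\be_q)$. This proves \eqref{eq:pairing}.
\end{proof}

Given a pairing and $\Psi=\sum_i\omega_i\otimes u_i\in\cH\otimes U$, put
\[
\Phi_\Psi=\sum_ic(\nu\wedge\omega_i)u_i\in\widehat H\otimes E .
\]

\begin{proposition}\label{prop:pairing}
We have $Q(\Phi_\Psi,\Phi_\Psi)=0$. If $L\Phi_\Psi=0$, then $\Psi\in\cX\otimes U$.
\end{proposition}

\begin{proof}
Since $\Phi_\Psi$ is bounded and $\nabla\Phi_\Psi=O(r^{-n})$, we can integrate by parts with no boundary term. Since $B_{\omega_j}$ is tangential, it is orthogonal to $\nu\wedge\omega_i$. So \eqref{eq:pairing} and Lemma \ref{lem:B} give
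\[
Q(\Phi_\Psi,\Phi_\Psi)=-\int_M\ip{\Phi_\Psi}{L\Phi_\Psi}=2\sum_{i,j}\Bigl\langle u_i,\ \Xi\Bigl(\int_M\nu\wedge\omega_i\wedge B_{\omega_j}\Bigr)u_j\Bigr\rangle=0 .
\]

Now assume $L\Phi_\Psi=0$. For $\omega=d\ip{p}{x}$ we have $\nabla\omega=t_pA$, so $B_\omega=0$. We may therefore modify $\Psi$ by elements of $\cX\otimes U$. In this way we arrange that $\Psi=df$ on $\Sigma_1$, where $f:\Sigma_1\to U$ is harmonic and tends to $0$.

The function $v=v_1-h_1=\ip{\nu_1}{x}-h_1$ on $\Sigma_1$ is harmonic, is not identically zero, and tends to $0$. By (F3) it has a leading term $v^\circ$, of degree $2-n-a$, say.

\smallskip
\noindent\emph{Claim. If $f\not\equiv0$, then its leading term is $v^\circ u$ for some $u\in U\setminus\{0\}$.}
\smallskip

Let the leading term $f^\circ$ have degree $2-n-b$. Take an orthonormal basis $\varepsilon_1,\dots,\varepsilon_n$ of $\Pi_1$ and define
\[
G=\sum_lc(Dv^\circ\wedge\varepsilon_l)\,D_lf^\circ\ :\ \Pi_1\setminus\{0\}\to E .
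\]
This does not depend on the basis. Since $v^\circ$ and $f^\circ$ are harmonic for the Euclidean Laplacian $\Delta_0$,
\[
\Delta_0G=2\sum_{j,l}c(DD_jv^\circ\wedge\varepsilon_l)\,D_jD_lf^\circ .
\]
On the other hand, Lemma \ref{lem:B} gives
\[
0=-L\Phi_\Psi=2\sum_{j,l}c(Ae_j\wedge e_l)\,\nabla^2f(e_j,e_l).
\]
We may take $e_j=\varepsilon_j+o(1)$. We also have $A=D^2v^\circ+o(r^{-n-a})$ and $\nabla^2f=D^2f^\circ+o(r^{-n-b})$. Hence $\Delta_0G=o(r^{-2n-a-b})$, and homogeneity forces $\Delta_0G=0$.

A harmonic function that is homogeneous of degree $2-n-j$ restricts to a spherical harmonic of degree $j$ on the unit sphere. So $G$ restricts to a spherical harmonic of degree $n+a+b$. But $Dv^\circ$ and $Df^\circ$ restrict to spherical harmonics of degrees $a+1$ and $b+1$, so $G$ restricts to a polynomial of degree at most $a+b+2$. Since $n>2$, we conclude that $G=0$.

At a point where $Dv^\circ\ne0$, choose $\varepsilon_1$ parallel to $Dv^\circ$. Then \eqref{eq:pairing} gives
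\[
0=|G|^2=|Dv^\circ|^2\sum_{l\ge2}|D_lf^\circ|^2 .
\]
Near such a point, $f^\circ$ is therefore a function of $v^\circ$. Both are harmonic, so this function is affine. By analyticity and decay at infinity, $f^\circ=v^\circ u$ everywhere. This proves the claim.

If $f\not\equiv0$, take $u$ from the claim and replace $\Psi$ by $\Psi-d\ip{\nu_1}{x}\otimes u$. This replaces $f$ by $f-vu=o(r^{2-n-a})$, which must vanish identically by the claim. So, modulo $\cX\otimes U$, the form $\Psi$ vanishes on $\Sigma_1$. By analyticity it vanishes on $M$.
\end{proof}

\begin{proposition}\label{prop:count}
Let $X$ be a subspace with $H\subset X\subset\widehat H$, on which $Q$ has index $i$. Let $\cV\subset\cH$ be a subspace such that $\cV\cap\cX=0$ and $\nu\wedge\omega\in X\otimes\Lambda^2$ for all $\omega\in\cV$.
\begin{enumerate}
\item If $m\ge N$ is the order of a Hadamard matrix, then $\dim\cV\le(m-1)i$.
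\item If $i=1$, then $\dim\cV\le n$.
\end{enumerate}
\end{proposition}

\begin{proof}
Take $\varphi_1,\dots,\varphi_i$ as in Lemma \ref{lem:linear}. For every pairing, the map
\begin{equation}\label{eq:inj}
\cV\otimes U\to E^i,\qquad\Psi\mapsto\bigl(Q(\varphi_l,\Phi_\Psi)\bigr)_{l=1}^i
\end{equation}
is injective. Indeed, let $\Psi$ be in its kernel. Since $Q(\Phi_\Psi,\Phi_\Psi)=0$, Lemma \ref{lem:linear} gives $L\Phi_\Psi=0$. Then $\Psi\in(\cV\cap\cX)\otimes U=0$ by Proposition \ref{prop:pairing}. Part (1) now follows from Lemma \ref{lem:hadamard}.

For (2) we argue as in \cite[Section 9]{CG}. Put $T\omega=Q(\varphi_1,\nu\wedge\omega)\in\Lambda^2$. Injectivity of \eqref{eq:inj} for $U=\R$, $E=\Lambda^2$ and $c(\xi)=\xi$ shows that $T$ is injective on $\cV$. If $\dim\cV\ge N$, then (F4) provides $\omega\in\cV\setminus\{0\}$ and an operator $P$ with $PT\omega=0$. Now $c(\xi)=P^{1/2}\xi$ is a pairing with $U=\R$ for which \eqref{eq:inj} sends $\omega$ to $0$. This is a contradiction.
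\end{proof}

\section{Proofs of Theorems \ref{A} and \ref{C}}

\begin{lemma}\label{lem:parallel}
If $d=1$, the hypotheses of Proposition \ref{prop:count} hold with $X=H\oplus\cJ$, with $i=I$, and with some $\cV$ of dimension at least $b_1+k+n-2$.
\end{lemma}

\begin{proof}
The index on $X$ is $I$ by Proposition \ref{prop:upper}. Rotate so that $\nu_\alpha=\sigma_\alpha\be_N$ with $\sigma_\alpha=\pm1$. The limits of $t_{\be_N}$ and $Z$ on the ends form the vectors $(\sigma_\alpha)$ and $(h_\alpha)$ in $\R^k$. These are linearly independent, again by Proposition \ref{prop:upper}.

Let $\cH'$ consist of those $\omega\in\cH$ for which there are $p,q\in\be_N^\perp$ with $q_\alpha=p+\sigma_\alpha h_\alpha q$ for all $\alpha$. By Lemma \ref{lem:forms}, $\dim\cH'\ge b_1+k-1+2n$. For $\omega\in\cH'$, comparing limits on the ends gives
\[
\nu\wedge\omega-t_{\be_N}\,\be_N\wedge p-Z\,\be_N\wedge q\in H\otimes\Lambda^2 .
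\]
Take $\cV$ to be a complement of $\cH'\cap\cX$ in $\cH'$. Its dimension is at least $b_1+k-1+2n-N$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{A}]
A hyperplane is stable, so $M$ is non-flat. Theorem \ref{B} gives $d=1$. Lemma \ref{lem:parallel} and Proposition \ref{prop:count}(2) give $b_1+k+n-2\le n$, so $k\le2$. Proposition \ref{prop:upper} gives $k\ge2$. By (F2), $M$ is a catenoid.
\end{proof}

\begin{proof}[Proof of Theorem \ref{C}]
(1) If $d=1$, combine Lemma \ref{lem:parallel} with Proposition \ref{prop:count}(1). This gives the second bound, which implies the first. If $d\ge2$, then no nonzero vector is parallel to every $\nu_\alpha$, so $\cH_0\cap\cX=0$. Apply Proposition \ref{prop:count}(1) with $X=H$ and $\cV=\cH_0$.

(2) Take $X=\widehat H$, and let $\cV$ be a complement of $\cX$ in $\cH$. Lemma \ref{lem:forms}, Proposition \ref{prop:count}(1) and Proposition \ref{prop:upper} give
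\[
(b_1+k-1)+nk-(n+1)\le n\widehat I\le n\bigl(I+k-1-\min\{d,n\}\bigr).
\]
This rearranges to $b_1+k-2\le n\bigl(I-\min\{d,n\}\bigr)$.
\end{proof}

\section{Proof of Theorem \ref{D}}\label{sec:example}

The example is one of the classical $O(2)\times O(6)$-invariant minimal hypersurfaces. Its instability reflects Sim\~oes's theorem that the minimal cone over $S^1\times S^5$ is not area-minimizing \cite{Sim}. We compute its index directly.

\subsection*{Construction}
The hypersurface $M=\{(\xi,\eta)\in\R^2\times\R^6:|\eta|=f(|\xi|)\}$ is minimal when $f=f(t)$ solves
\[
\frac{f''}{1+f'^2}+\frac{f'}t=\frac5f .
\]
Put $z=\sqrt5\,t/f$ and $\sigma=f'/\sqrt5$, and let a dot denote differentiation with respect to $\log t$. The equation becomes
\begin{equation}\label{eq:ode}
\dot z=z(1-\sigma z),\qquad\dot\sigma=(1+5\sigma^2)(z-\sigma).
\end{equation}
The origin is a saddle. Its unstable manifold is the graph of a smooth odd function
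\[
\sigma=\phi(z)=\tfrac12z+\tfrac7{32}z^3+O(z^5).
\]
Solving $f'=\sqrt5\,\phi(\sqrt5\,t/f)$ with $f(0)=1$ gives a smooth even solution near $t=0$, which we continue for $t>0$. By \eqref{eq:ode}, $\sigma$ stays positive. Hence $f\ge1$ and $z\le\sqrt5\,t$. Since $\dot\sigma\le0$ when $\sigma\ge z$, also $\sigma\le\sqrt5\,t$. So $f$ exists for all $t$, and $M$ is a properly embedded copy of $\R^2\times S^5$.

With $W=\sqrt{1+f'^2}$, the dilation Jacobi field is
\[
Z=\frac{f-tf'}{W}=\frac{f\,(1-\sigma z)}{W}.
\]

\subsection*{$Z$ has a zero}
Suppose that $\sigma z<1$ for all $t$. Then $z$ increases to a limit $z_\infty\in(0,\infty]$. The second equation in \eqref{eq:ode} gives $\sigma\to z_\infty$, so $z_\infty\le1$. The first equation then forces $z_\infty=1$. In particular, $\epsilon:=1-z>0$.

Put $\delta=z-(2-z^2)\sigma$. For small $t$ we have $\delta=z^3/16+O(z^5)>0$. Moreover,
\[
\dot\delta=p(z,\sigma):=z(1-\sigma z)(1+2\sigma z)-(2-z^2)(1+5\sigma^2)(z-\sigma).
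\]
Direct computation gives
\[
p\Bigl(z,\frac z{2-z^2}\Bigr)=\frac{z^3(1-z^2)^2}{(2-z^2)^2}>0\quad(0<z<1),\qquad\partial_\sigma p(1,1)=3 .
\]
Thus $\delta$ stays positive. By the mean value theorem, $\dot\delta\ge-\frac72\delta$ for large $t$. For large $t$ we also have
\[
\dot\epsilon=-\frac{2z(1+z)\epsilon+z^2\delta}{2-z^2}\le-\tfrac72\epsilon-\tfrac12\delta .
\]
Hence $(\epsilon/\delta)^{\displaystyle\cdot}\le-\frac12$ for all large $t$. This contradicts $\epsilon/\delta>0$.

\subsection*{The zero is unique and simple}
On the curve $\sigma z=1$ we have $(\sigma z)^{\displaystyle\cdot}=(1+5\sigma^2)(z^2-1)$. At the first zero $t_0$ of $Z$ this derivative is nonnegative, and the rest point $(1,1)$ cannot be reached in finite time. So $z(t_0)>1$, the zero is simple, and the trajectory enters the region
\[
\{z>1,\ 1/z<\sigma<z^2\}.
\]
The flow points strictly inward along the lower boundary of this region, by the formula just given. It does so along the upper boundary too, since there
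\[
(z^2-\sigma)^{\displaystyle\cdot}=z(z-1)^2(5z^3+3z^2+z-1)>0 .
\]
Thus $Z<0$ for all $t>t_0$.

\subsection*{The index}
The induced metric is $W^2dt^2+t^2g_{S^1}+f^2g_{S^5}$. Write $u\in C_c^\infty(M)$ as $u_0+u_1+u_2$, where
\begin{itemize}
\item $u_0$ depends only on $t$;
\item $u_1$ has mean zero on each circle;
\item $u_2$ is constant on each circle and has mean zero on each $S^5$.
\end{itemize}
This splitting is $Q$-orthogonal. Put $V_1=t^{-2}$ and $V_2=5f^{-2}$. The first nonzero eigenvalues of $S^1$ and $S^5$ are $1$ and $5$, so
\begin{equation}\label{eq:modes}
Q(u_j,u_j)\ge\int_MW^{-2}(\partial_tu_j)^2+(V_j-|A|^2)u_j^2\qquad(j=1,2).
\end{equation}
The components of $\nu=W^{-1}(-f'\xi/|\xi|,\ \eta/|\eta|)$ are Jacobi fields. Hence $f'/W$ and $1/W$ are positive solutions, for $t>0$, of the ordinary differential equations $(L-V_1)w=0$ and $(L-V_2)w=0$ respectively. By Jacobi's criterion in the variable $t$, the right side of \eqref{eq:modes} is nonnegative when $u_j$ vanishes near $\{t=0\}$. That set has codimension two, so a logarithmic cutoff gives $Q(u_j,u_j)\ge0$ in general.

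If $u_0(t_0)=0$, then $u_0=wZ$ with $w$ smooth and compactly supported, and $Q(u_0,u_0)=\int Z^2|\nabla w|^2\ge0$. So $Q\ge0$ on a subspace of codimension one, and $\Ind(M)\le1$.

Finally, $\max\{Z,0\}$ is Lipschitz, has compact support, and is a null vector of $Q$. If $M$ were stable, it would be a weak solution of $Lu=0$, hence smooth. This is false because the zero at $t_0$ is simple. Therefore $\Ind(M)=1$. \qed

\end{document}
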